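\documentclass[11pt, a4paper]{article}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{geometry, microtype}

\newtheorem{thm}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\re}{\operatorname{Re}}

\title{Uniformization of finite branched covers over the Riemann sphere in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a compact Riemann surface of genus at least two, given as a branched cover over the sphere or as a plane algebraic curve, can be uniformized in deterministic polynomial time. Generators of its Fuchsian group are found to $N$ digits with a number of bit operations polynomial in $N$ and in the size of the input, uniformly in the genus. The algorithm minimizes a strictly convex functional. When the branch points are algebraic, we also compute an exact equation of the cover from its monodromy. In particular, the Belyi map of a dessin is found in time polynomial in the number of edges and the size of the Galois orbit. This rests on a form of Riemann's existence theorem with a polynomial height bound.
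\end{abstract}

\section{Introduction}

This paper is concerned with computing the uniformization of a compact Riemann surface presented as a finite branched cover over the sphere. Such a presentation consists of finitely many points and permutations. By the uniformization theorem it determines a Fuchsian group, provided that the genus is at least two, and by Riemann's existence theorem it determines an algebraic curve. We prove that both objects can be found in polynomial time.

Our starting point is the work of Bobenko, Dimitrov and Sechelmann \cite{BDS}. They lift a Delaunay circle pattern from the sphere to the cover and show that its intersection angles are realized by a unique hyper-ideal circle pattern on a hyperbolic surface. This pattern minimizes a convex functional, so a Fuchsian group can be computed from it. The group is a discrete substitute for the classical one, and no error estimate is given in \cite{BDS}.

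The use of circles for such purposes goes back to Thurston and to Rodin and Sullivan \cite{RS}. It was applied to dessins by Bowers and Stephenson \cite{BowSte}. A parallel theory, based on discrete conformal factors, has its own uniformization theorems \cite{GGLSW,LLRZ} and convergence results \cite{WZ,LL}. The error bounds known for these methods are at best powers of the mesh size. Hence they guarantee $N$ digits only on meshes of size exponential in $N$.

Other numerical methods pass between equations and Fuchsian groups for special families, such as hyperelliptic curves \cite{BuSi,Sep}. The computability of uniformization was studied by Rettinger \cite{Ret}. For the Riemann map of a planar polygon, Bishop \cite{Bis} gave an algorithm which is linear in the number of vertices and nearly linear in the number of digits. To our knowledge, no polynomial time algorithm has been given for the uniformization of general algebraic curves. Theorem \ref{thm_fuchs} provides one.

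The problem of finding an equation of a cover has been studied mostly for three branch points, where it asks for the Belyi map of a dessin; see the survey \cite{SV}. Successful methods first approximate the curve and then recognize algebraic numbers \cite{KMSV,BBGK}. We follow this strategy, for which we know of no polynomial running time bound on general dessins. The closest results are the polynomial time computations on modular curves in \cite{EC}, and Javanpeykar's polynomial bounds for the Arakelov invariants of Belyi curves \cite{Jav}. For the height of a plane equation of a cover with $d$ sheets and genus $g$, Bilu and Strambi \cite{BiSt} gave a bound which is exponential in $gd$. Theorem \ref{thm_height} gives a model of polynomial height, and Theorem \ref{thm_exact} gives a polynomial time algorithm.

Our discretization keeps the outline of \cite{BDS}. We lift a cell decomposition from the sphere, record the ramification in the linear term of a strictly convex functional, and minimize. However, we attach to each cell a polynomial instead of a circle, and we let the cells shrink geometrically towards the branch points. This device comes from the $hp$ finite element method \cite{GB}. The point is to control all constants as the genus grows and the branch points collide, which we do with Koebe's distortion theorem. The height bound uses Bost's slope method \cite{Bost} and a theorem of Dwork and Robba \cite{DR}. The same identity which bounds the height also bounds the condition number of the numerical problem.

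\section{Definitions and notations} \label{Sec_def}

Let $p : S \to \hat{\CC}$ be a connected holomorphic branched cover with $d \geq 2$ sheets, whose branch points are among $a_1,\dots,a_m,\infty$. We write $z = x+iy$ both for the coordinate on $\CC$ and for the function $p$ on $S$. After an affine change of $z$ we may assume that, for some integer $L$,
\begin{equation} \label{Eqn_norm}
16 \leq \re a_1, \qquad \re a_j + 16 \leq \re a_{j+1}, \qquad |a_j| \leq 2^L .
\end{equation}
Thus $L$ grows only logarithmically when branch points collide. Cut the plane along the vertical rays going down from the points $a_j$. The preimage of the slit plane consists of $d$ sheets. Crossing the $j$-th ray from left to right permutes them by some permutation $\sigma_j$.

\begin{Def}
The \emph{covering data} of $p$ consist of

\smallskip
\noindent (a) the points $a_1,\dots,a_m$ and the integer $L$, subject to (\ref{Eqn_norm});

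\smallskip
\noindent (b) the permutations $\sigma_1,\dots,\sigma_m$.

\smallskip
\noindent Their \emph{size} is $s = d+m+L$.
\end{Def}

Running time is counted in bit operations. In Section \ref{Sec_fuchs} the $a_j$ are arbitrary complex numbers whose digits are read on demand. An algebraic number is given by its minimal polynomial and an isolating approximation, and a number field in $\CC$ by a primitive element. The letter $C$ denotes absolute constants, which may change from line to line.

Let $V = p^{-1}\{a_1,\dots,a_m,\infty\}$, and let $e_P$ be the ramification index of $P \in V$. A neighborhood of $P$ is mapped conformally onto the unit disk $\disk$ by
$$\zeta_P = \big((z-a_j)/8\big)^{1/e_P} \ \text{ if } p(P)=a_j, \qquad \zeta_P = \big(2^{L+1}/z\big)^{1/e_P} \ \text{ if } p(P)=\infty .$$
Put $r(z) = \min_j |z-a_j|$. About every point of $S \setminus V$ there is an embedded Euclidean disk of radius $r$. The base point $P_0$ is the point of the first sheet over $z=0$. Integrals over $S$ are taken with respect to $dx\,dy$, and $\|\cdot\|$ is the $L^2$ norm unless stated otherwise.

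Choose Gaussian integers $\hat a_j$ with $|\hat a_j - a_j| \leq 1$. The loop $\gamma_j$ goes from $0$ up to height $2^{L+1}$, then horizontally, then down to $\hat a_j + 3i$. It runs counterclockwise around the square $\hat a_j + [-3,3]^2$ and returns the same way. Its monodromy is $\sigma_j$, and $r \geq 2$ along it. Since $1/r \leq \sum_j 1/|z-a_j|$,
\begin{equation} \label{Eqn_length}
\int_{\gamma_j} \frac{|dz|}{r} \leq CmL .
\end{equation}
Every $z$ with $r(z) \geq 1/2$ and $|z| \leq 2^{L+4}$ is joined to $0$ by a path obeying the same bound: take a segment with detours along the circles $|z-a_j|=1/2$.

\section{Fuchsian uniformization of branch covers} \label{Sec_fuchs}

Assume that $S$ has genus $g \geq 2$. Let $f$ be the multivalued inverse of the universal covering $\disk \to S$, normalized by $f(P_0)=0$ and $f'(P_0)>0$. A word in the loops $\gamma_j^{\pm1}$ is \emph{closed} if its lift from $P_0$ is closed. Continuation along such a word replaces $f$ by $A \circ f$, with $A \in SU(1,1)/\{\pm 1\}$. These matrices form the Fuchsian group $\Gamma$ with $S = \disk/\Gamma$. A spanning tree on the set of sheets gives at most $dm$ closed words, of length less than $2d$, whose matrices generate $\Gamma$.

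\begin{thm} \label{thm_fuchs}
There is a deterministic algorithm which, given covering data of size $s$ and genus at least two, a closed word of length $\ell$ and an integer $N$, computes the matrix of the word and the first $N$ Taylor coefficients of $f$ at $P_0$, with error at most $2^{-N}$, in time $(s+\ell+N)^C$. In particular, generators of $\Gamma$ are computed to $N$ digits in time $(s+N)^C$.
\end{thm}

\begin{cor} \label{cor_curve}
Let an absolutely irreducible plane curve of geometric genus at least two be given by a polynomial of degree $n$ with integer coefficients of $b$ bits. Then generators of a Fuchsian group uniformizing its normalization can be computed to $N$ digits in time $(n+b+N)^C$.
\end{cor}

Closed oriented surfaces glued from $n$ equilateral triangles or $n$ unit squares are covers with $3n$ or $4n$ sheets and three branch points. Hence Theorem \ref{thm_fuchs} applies to them too, without any condition on the cone angles.

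\section{Algebraic equations of branch covers} \label{Sec_exact}

Now let the genus be arbitrary and let the $a_j$ be algebraic. An \emph{equation} of the cover is the minimal polynomial $F(z,Y)$ of a function which generates $\CC(S)$ over $\CC(z)$ and has poles only over $\infty$. The triple $(S,p,P_0)$ has no nontrivial automorphisms. Therefore it is defined over its field of moduli $K$ relative to $\QQ(a_1,\dots,a_m)$, which is a number field. Put $D = [K:\QQ]$.

\begin{thm} \label{thm_exact}
There is a deterministic algorithm which, given covering data with algebraic branch points, computes a number field and an exact equation of the cover over it, in time $(s+D)^C$. Here $s$ includes the bit length of the $a_j$. The number $D$ need not be known in advance.
\end{thm}

A dessin with $d$ edges is the same as covering data with $m=2$, where we may take $a_1=16$ and $a_2=32$. If its Galois orbit has $D_0$ elements, then $D \leq dD_0$. Moreover $D_0 \leq (d!)^2$.

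\begin{cor}
The Belyi map of a dessin can be computed exactly in time $(d+D_0)^C$, and hence always in time $d^{\,Cd}$.
\end{cor}

The dependence on $D_0$ cannot be removed, since the coefficient field of any equation has degree at least $D_0$. Theorem \ref{thm_exact} requires equations with small coefficients. Let $h$ denote the absolute logarithmic Weil height. The height of a polynomial is that of its coefficient vector.

\begin{thm} \label{thm_height}
Let $a_1,\dots,a_m$ be distinct nonzero algebraic numbers, not necessarily satisfying (\ref{Eqn_norm}), and let $P_0$ be any point over $0$. Then the cover has an equation $F \in K[z,Y]$, monic of degree $d$ in $Y$ and of degree at most $(m+2)d$ in $z$, with
$$h(F) \leq (dm)^C \big(1 + \max_j h(a_j)\big).$$
\end{thm}

\section{Spaces of piecewise polynomials} \label{Sec_spaces}

\subsection{The cell decomposition}

Fix an integer $J \geq 2L+2d+10$ and put $\delta = 2^{-J}$. Choose $a_j' \in \frac{\delta}{64}\ZZ[i]$ with $|a_j'-a_j| \leq \delta/64$. For each $c \in \{0, \re a_1', \dots, \re a_m'\}$, mark those of the points
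$$c + \frac{l\delta}{64} \quad (|l| \leq 64), \qquad c \pm 2^{n}\Big(1+\frac{l}{64}\Big) \quad (|n| \leq J,\ 0 \leq l \leq 64)$$
which lie in $[-2^J,2^J]$, where $l$ and $n$ are integers. Every interval $I$ of the resulting partition has length at most $\max(\delta, \operatorname{dist}(I,c))/64$, for each $c$. Do the same with the imaginary parts and form the product grid. Discard the cells inside the squares $a_j' + [-\delta,\delta]^2$.

The lifts of the remaining cells will be called \emph{rectangles}, and their union is denoted by $S'$. The rest of $S$ consists of one \emph{cap} around each $P \in V$. Outside the discarded squares, the $j$-th ray can be slid onto the grid line below $a_j'$. So the gluing of the rectangles is read off from the $\sigma_j$.

There are at most $Cdm^2J^2$ rectangles, of aspect ratio at most $2^{2J+7}$. Let $\rho \geq \delta$ be the distance from a rectangle to $a_j'$ in the maximum norm. Then its sides are at most $\rho/64$, while $|z-a_j| \geq 63\rho/64$ on it. Hence
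\begin{equation} \label{Eqn_sides}
\text{the sides of a rectangle are at most } r(z)/63 \text{ for each of its points } z.
\end{equation}

\begin{Def}
The space $\W$ consists of the continuous real functions on $S$ which are constant on each cap, and on each rectangle are polynomials of degree at most $4J$ in $x$ and in $y$.
\end{Def}

As coordinates on $\W$ we use the values on the caps and the remaining values at the $(4J+1)^2$ equally spaced nodes of each rectangle. Thus $\dim \W \leq Cdm^2J^4$.

Let $\tau$ be equal to $1$ on $[-1,1]$, to $0$ outside $[-2,2]$, and linear in between. Put $T(z) = \tau(x)\tau(y)$. On the domain of $\zeta_P$ define
\begin{align*}
\chi_P &= T(z-a_j'), & \psi_P &= T\big((z-a_j')/\delta\big) && \text{if } p(P)=a_j,\\
\chi_P &= 1-T(z/2^{L+2}), & \psi_P &= 1-T(z/2^{J-1}) && \text{if } p(P)=\infty,
\end{align*}
and extend these functions by zero. They are bilinear on each rectangle. We have $\psi_P=1$ on the cap of $P$, and $\|\nabla \psi_P\|^2 \leq Cd$. On the support of $\psi_P$,
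\begin{equation} \label{Eqn_small}
\chi_P = 1 \quad \text{and} \quad |\zeta_P| \leq 2^{-J/(2d)} \leq 1/2 .
\end{equation}

\subsection{Approximation}

For a rectangle $R$, let $R^* \subset \CC^2$ be the polydisk in the variables $x,y$ which has the same center as $R$ and whose radii are $15$ times the sides of $R$. Suppose that $R$ is a unit square and that $\Phi$ is holomorphic and bounded by $B$ on $R^*$. By Cauchy's estimate on lines through the center, the Taylor polynomial $\Phi_n$ of total degree $n$ satisfies
\begin{equation} \label{Eqn_taylor}
|\Phi - \Phi_n| \leq 10^{-n} B \quad \text{on the concentric polydisk of radius } 3/2 .
\end{equation}

\begin{Def}
Let $\Phi$ be a continuous real function on $S$, possibly multivalued with branches differing by constants. We call it \emph{$B$-regular} if

\smallskip
\noindent $\bullet$ on each rectangle $R$, the difference between $\Phi$ and its value at the center extends holomorphically to $R^*$, with bound $B$;

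\smallskip
\noindent $\bullet$ on the support of each $\psi_P$, the gradient of $\Phi$ with respect to $\zeta_P$ is bounded by $B$.
\end{Def}

\begin{lem} \label{lem_approx}
For every $B$-regular $\Phi$ there is a function $\Phi'$, locally of the form required in $\W$, such that $\Phi-\Phi'$ is single-valued and
$$\sup_S |\Phi-\Phi'| + \|\nabla(\Phi-\Phi')\| \leq s^C B \, 2^{-J/(2d)} .$$
\end{lem}

\begin{proof}
Put $\hat\Phi = \Phi - \sum_P \psi_P\,(\Phi - \Phi(P))$. By (\ref{Eqn_small}) and the conformal invariance of the Dirichlet integral, $\Phi - \hat\Phi$ obeys the stated bound. The function $\hat\Phi$ is constant on the caps and satisfies the first regularity condition with constant $CB$.

Let $\Phi'$ interpolate $\hat\Phi$ at the nodes. It is continuous, because adjacent rectangles share whole sides. Rescale a rectangle to the unit square and put $n=4J$. Equally spaced interpolation in one variable has Lebesgue constant at most $2^n$. With Markov's inequality, interpolation on the square has norm at most $Cn^24^n$ from $C^0$ to $C^1$. It reproduces the Taylor polynomial, so by (\ref{Eqn_taylor}) the $C^1$ error is at most $CB\,2^{-4J}$. Undoing the scaling multiplies the Dirichlet integral by at most the aspect ratio. Summation over the rectangles finishes the proof.
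\end{proof}

The next lemma turns an error bound in the mean into bounds for derivatives.

\begin{lem} \label{lem_recover}
Let $R$ be a unit square and let $\Phi$ be holomorphic and bounded by $B$ on $R^*$. Suppose that $\int_R |\Phi-\Psi| \leq \eta$. Let $\Pi_n$ be the orthogonal projection onto the polynomials of degree at most $n$ in each variable. Then for $n \geq 2$ and $0 \leq k \leq n$,
$$\|\Phi - \Pi_n \Psi\|_{C^k(R)} \leq n^{C(k+1)} \big(\eta + 10^{-n}B\big).$$
\end{lem}

\begin{proof}
Legendre polynomials are bounded by one, so $\Pi_n$ has norm at most $(n+1)^4$ from $L^1$ to $C^0$. Write $\Phi - \Pi_n\Psi = (\Phi-\Phi_n) + \Pi_n(\Phi_n - \Psi)$. Apply (\ref{Eqn_taylor}) and Cauchy's estimate to the first term, and Markov's inequality to the second.
\end{proof}

\section{Variational principle for the hyperbolic metric} \label{Sec_var}

In this section $g \geq 2$. Write the hyperbolic metric as $e^u|dz|$, so that $\Delta u = e^{2u}$ on $S \setminus V$. We split off its singularities by putting
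$$u_0 = \sum_{p(P) \neq \infty} \Big(\frac{1}{e_P}-1\Big) \chi_P \log|z-p(P)| \; - \sum_{p(P)=\infty} \Big(\frac{1}{e_P}+1\Big) \chi_P \log|z|, \qquad v = u-u_0 ,$$
where the sums run over $P \in V$. Direct integration shows that $A_0 = \int_S e^{2u_0}$ lies between $1$ and $e^{s^C}$.

\begin{lem} \label{lem_metric}
\emph{(i)} About each point $z_0$ of $S \setminus V$, the function $u-u(z_0)$ extends holomorphically in $x,y$ to the polydisk of radius $r(z_0)/4$, with bound $C$. Moreover $e^u \leq 2/r$ and $|\nabla u| \leq C/r$.

\emph{(ii)} The function $v$ extends continuously to $S$. It is $s^C$-regular, and $|v| \leq M$ with $M = s^C$.
\end{lem}

\begin{proof}
The disk of radius $r(z_0)$ about $z_0$ is embedded in $S$. Hence it lifts to a \emph{univalent} map $\phi$ into $\disk$, and we may assume $\phi(z_0)=0$. With $\bar\phi(t) = \overline{\phi(\bar t)}$ we have
\begin{equation} \label{Eqn_liouville}
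u = \log 2 + \tfrac12 \log \phi'(x+iy) + \tfrac12 \log \bar\phi'(x-iy) - \log\big(1 - \phi(x+iy)\,\bar\phi(x-iy)\big).
\end{equation}
On the disk of half the radius, Schwarz's lemma gives $|\phi| \leq 1/2$, and Koebe's theorem gives $|\phi''/\phi'| \leq C/r(z_0)$. Also $|\phi'(z_0)| \leq 1/r(z_0)$. This proves (i).

The same argument shows that the logarithm of the density of the metric in the coordinate $\zeta_P$ has gradient at most $C/(1-|\zeta_P|)$. Where $\chi_P=1$, this logarithm differs from $v$ by a constant. So $v$ is continuous at $P$ and satisfies the second regularity condition. The first one holds with constant $CL$, by (i), (\ref{Eqn_sides}) and the formula for $u_0$.

It remains to bound $v$. Consider the part of $S$ where $r \geq 1/2$ and $|z| \leq 2^{L+4}$. Any two sheets are joined by fewer than $d$ lifted loops $\gamma_j^{\pm1}$. By (i) and (\ref{Eqn_length}), the oscillation of $u$ on this part is at most $CdmL$, while $|u_0| \leq CL$ there. On each remaining disk, $\chi_P=1$ and $|\zeta_P| \leq 8^{-1/d}$, so $v$ oscillates by at most $C\log d$. Thus the oscillation of $v$ on $S$ is at most $s^C$. Finally,
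$$\int_S e^{2v} e^{2u_0} = 4\pi(g-1), \qquad 1 \leq g-1 \leq md .$$
In view of the bounds on $A_0$, there is a point where $|v| \leq s^C$.
\end{proof}

Put $\kappa_P = 2\pi(e_P-1)$ if $p(P)$ is finite, and $\kappa_P = -2\pi(e_P+1)$ otherwise. Green's formula, applied outside small circles around $V$, gives
\begin{equation} \label{Eqn_weak}
\int_{S'} \nabla u \cdot \nabla \varphi + \int_S e^{2u}\varphi = \sum_{P \in V} \kappa_P\, \varphi(P) \qquad \text{for all } \varphi \in \W .
\end{equation}
Let $E(t) = \sum_{n=0}^{4J} t^n/n!$. We define the functional
\begin{equation} \label{Eqn_functional}
\U(w) = \int_{S'} \Big( \tfrac12 |\nabla w|^2 + \nabla u_0 \cdot \nabla w + \tfrac12 e^{2u_0} E(2w) \Big) - \sum_{P \in V} \kappa_P\, w(P), \qquad w \in \W .
\end{equation}

\begin{thm} \label{thm_var}
The functional $\U$ is strictly convex and has a unique minimum. Let $J \geq s^{C_0}$, with $C_0$ a suitable absolute constant. Suppose that $w \in \W$ satisfies $\U(w) \leq \U(w') + 2^{-J}$ for all $w' \in \W$ with $\sup|w'| \leq M+1$, as the minimum does. Then
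$$\int_{S'} |w-v|\, e^{2u_0} \leq 2^{-J/(5d)} .$$
\end{thm}

\begin{proof}
Taylor polynomials of even degree of the exponential are positive on the real line, so $E''>0$. Since $E$ also grows faster than linearly in both directions, the first assertion follows.

Let $v' \in \W$ be the approximation of $v$ from Lemma \ref{lem_approx}, and put $\varphi = w-v'$. For $C_0$ large we have $|v'| \leq M+1$, and both $E'$ and $E''$ are within $2^{-J}$ of the exponential on $[-2M-4,2M+4]$. By (\ref{Eqn_weak}), the derivative of $\U$ at $v'$ in the direction $\varphi$ equals
$$\int_{S'} \nabla(v'-v)\cdot\nabla\varphi + \int_{S'} e^{2u_0}\big(E'(2v') - e^{2v}\big)\varphi - \sum_P A_P\,\varphi(P),$$
where $A_P$ is the hyperbolic area of the cap of $P$. By Schwarz's lemma and (\ref{Eqn_small}), $A_P \leq C\,2^{-J/d}$.

To estimate $\varphi(P)$, integrate $\nabla\varphi$ radially from the cap to the annulus $4 \leq |z-a_j| \leq 5$, or to $2^{L+1} \leq |z| \leq 2^{L+2}$ if $p(P)=\infty$. On these annuli $u_0=0$. Averaging and the Cauchy--Schwarz inequality give
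$$|\varphi(P)| \leq C\int_{S'} e^{2u_0}|\varphi| + C\sqrt{J}\,\|\nabla\varphi\| .$$
Consequently the derivative is bounded in absolute value by
$$\eta \Big( \|\nabla\varphi\| + \int_{S'} e^{2u_0}|\varphi| \Big), \qquad \eta = e^{s^C} 2^{-J/(2d)} .$$

The convex function $t \mapsto \frac12 E(2v'+2t)$ has second derivative at least $e^{-2M-4}$ for $|t| \leq 1$. So it exceeds its tangent at $0$ by at least $c\min(t^2,|t|)$, where $c = \frac12 e^{-2M-4}$. Put $I = \int_{S'} e^{2u_0}\min(\varphi^2,|\varphi|)$. Since $|t| \leq 1 + \min(t^2,|t|)$,
$$2^{-J} \geq \U(w) - \U(v') \geq \tfrac12\|\nabla\varphi\|^2 + cI - \eta\big(\|\nabla\varphi\| + A_0 + I\big).$$
For $C_0$ large, $\eta \leq c/2$, and it follows that $I \leq e^{s^C}2^{-J/(2d)}$. Finally,
$$\int_{S'} e^{2u_0}|w-v| \leq I + \sqrt{A_0 I} + A_0\sup|v-v'| \leq e^{s^C} 2^{-J/(4d)} .$$
The constants here do not depend on $C_0$. Enlarging $C_0$ gives the claim.
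\end{proof}

\section{Proof of Theorem \ref{thm_fuchs}} \label{Sec_proof_fuchs}

\subsection{Algorithm for uniformization}

Choose $n = (s+\ell+N)^{C_1}$ and then $J = n^{C_2}$, with sufficiently large absolute constants $C_1$ and $C_2$.

\medskip
\noindent \textbf{Step 1.} Construct the rectangles and their gluing.

\medskip
\noindent \textbf{Step 2.} Find a rational $w \in \W$ as in Theorem \ref{thm_var}.

For rational $w$, the value $\U(w)$ can be computed to any precision in time polynomial in $J$, the bit length of $w$ and the number of digits. Indeed, on each rectangle $R$ the function $E(2w)$ is an explicit rational polynomial of degree at most $16J^2$ in each of two variables. The functions $e^{2u_0}$ and $\nabla u_0$ are elementary, and are holomorphic and bounded by $2^{CJ}$ on $R^*$. By (\ref{Eqn_taylor}) they can be replaced by Taylor polynomials of polynomial degree, which are obtained by power series arithmetic. It remains to integrate polynomials over rectangles.

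The ellipsoid method \cite[Theorem 4.3.13]{GLS} approximately minimizes a convex function, given by such an evaluation procedure, over a cube. Its running time is polynomial in the dimension, the bit length of the cube and the number of digits. We apply it to the cube in $\W$ where all coordinates are at most $M+2$ in absolute value.

\medskip
\noindent \textbf{Step 3.} Recover $u$ along the lift of the given word.

By (\ref{Eqn_length}), this path can be cut into at most $\ell s^C$ segments. Each of them lies in a rational square $Q$, centered on the path, with side between $r/128$ and $r/64$. We include one such square centered at $P_0$. On these squares $|u_0| \leq CL$. Hence, by Theorem \ref{thm_var}, the function $u_0+w$ approximates $u$ in $L^1(Q)$ with error $2^{CL-J/(5d)}$.

Rescale $Q$ to a unit square and compute $\Pi_n(u_0+w)$, integrating as in Step 2. By Lemmas \ref{lem_recover} and \ref{lem_metric}, this polynomial approximates $u$ in $C^{N+1}$ with error at most $2^{-n}$.

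\medskip
\noindent \textbf{Step 4.} Integrate the moving frame.

Let $G(z) \in SU(1,1)$ be the isometry which maps $0$ to $f(z)$ and whose derivative at $0$ has argument $\arg f'(z)$. It starts as the identity at $P_0$ and ends, up to sign, as the matrix of the word. It satisfies
$$G^{-1}dG = \frac12 \begin{pmatrix} i\alpha & e^u dz \\ e^u d\bar z & -i\alpha \end{pmatrix}, \qquad \alpha = u_x\,dy - u_y\,dx .$$
Indeed, both sides are unchanged when $f$ is composed with an isometry. At a point where $f=0$ and $f'>0$, the identity says that $df = \frac12 e^u dz$ and $d\arg f' = \alpha$, which follows from (\ref{Eqn_liouville}).

Parametrize each segment by $[0,1]$. By Lemma \ref{lem_metric}(i), the coefficient matrix has norm at most $C$. Using Step 3 and a Taylor polynomial of the exponential, replace it by a polynomial matrix of polynomial degree, with error $C2^{-n}$. Then $n$ Picard iterations give the transport matrix of the segment with error $C2^{-n}$. These matrices have norm at most $C$. So their product is obtained with error $e^{\ell s^C}2^{-n} \leq 2^{-N}$.

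\medskip
\noindent \textbf{Step 5.} Compute the Taylor coefficients of $f$.

Setting $x-iy=0$ in (\ref{Eqn_liouville}) gives, near $P_0$,
$$f'(z) = \tfrac12 \exp\big(2u(z/2,-iz/2) - u(0,0)\big).$$
The required derivatives of $u$ at $P_0$ are known from Step 3. Every step takes polynomial time, and Theorem \ref{thm_fuchs} is proved.

\subsection{Curves given by an equation}

We record a standard fact about numerical monodromy.

\begin{lem} \label{lem_monodromy}
Let $F(z,Y)$ be monic in $Y$, with coefficients in a given number field in $\CC$ and with nonzero discriminant $\Delta(z)$. Let $\gamma$ be a polygonal loop with rational vertices which avoids the zeros of $\Delta$. Then the permutation of the roots of $F$ along $\gamma$ can be computed in time polynomial in the total bit length $b$ of these data, written densely.
\end{lem}

\begin{proof}
We may assume that $\Delta$ has zeros. Let $\rho(z)$ be the distance to them. By Liouville's inequality, $\rho$ and $|\Delta|$ lie between $e^{-b^C}$ and $e^{b^C}$ on $\gamma$. The roots are holomorphic and bounded by $e^{b^C}$ on the disk of radius $\rho(z)$ about each $z \in \gamma$. Hence on $\gamma$ they are at least $e^{-b^C}$ apart.

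As in (\ref{Eqn_length}), the loop can be traversed in $b^C$ steps of size at most $\rho/4$. In each step, a Taylor polynomial of degree $b^C$ predicts a root at the next point to within a third of the separation. Its coefficients come from a recursion which divides only by the value of $\partial F/\partial Y$, and so loses polynomially many digits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_curve}]
Make the equation monic by multiplying $Y$ by the leading coefficient. Take for the $a_j$ the zeros of the discriminant. The logarithms of their sizes and inverse distances are bounded above by $(n+b)^C$. For each pair $j \neq l$, at most one integer $t \in [0,m^2]$ satisfies
$$\big|\re\big((1+ti)(a_j-a_l)\big)\big| < \frac{|a_j-a_l|}{4m^2+4}.$$
So multiplication by a suitable $1+ti$ and by a power of two, followed by a translation, achieves (\ref{Eqn_norm}) with $L \leq (n+b)^C$. Lemma \ref{lem_monodromy} gives the $\sigma_j$, and Theorem \ref{thm_fuchs} applies.
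\end{proof}

\section{Differentials on curves over number fields}

Here we state the tools for Theorems \ref{thm_exact} and \ref{thm_height}. For a place $\nu$ of a number field $K'$, let $|\cdot|_\nu$ extend one of the usual absolute values of $\QQ$, and put $\epsilon_\nu = [K'_\nu:\QQ_\nu]/[K':\QQ]$.

Let $X$ be a curve of genus $\tilde g \geq 2$ which has a stable model over the integers of $K'$. Its holomorphic differentials carry a norm at every place. At an infinite place, $\|\omega\|_\nu^2 = \frac i2\int \omega\wedge\bar\omega$. At a finite place, the unit ball consists of the sections of the dualizing sheaf of the model. If $\Omega$ is the exterior product of a basis over $K'$, then the stable Faltings height is
$$h_F(X) = -\sum_\nu \epsilon_\nu \log\|\Omega\|_\nu .$$

\begin{thm} \label{thm_Bost} \emph{(Bost; see \cite[Appendice]{GR})}
There is an absolute constant $C$ such that $h_F(X) \geq -C\tilde g$.
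\end{thm}

\begin{thm} \label{thm_DR} \emph{(Dwork and Robba \cite{DR}; see also \cite{BB})}
Let $q$ be a prime. Suppose that a cover of the projective line of degree $n$ over $\CC_q$ has no branch point in the disk $|z|<\rho$. Then it splits into $n$ analytic sections over the disk $|z|<\rho/c_q$, where $c_q=1$ if $q>n$, and $c_q = n\,q^{1/(q-1)}$ otherwise.
\end{thm}

\begin{lem} \label{lem_disk}
Let $\nu$ be a finite place and $\|\omega\|_\nu \leq 1$. Let $t$ map an open subset of the $\nu$-adic analytic curve $X$ isomorphically onto the open unit disk. Then $\omega = \sum_n c_n t^n\,dt$ with all $|c_n|_\nu \leq 1$.
\end{lem}

\begin{proof}
We use the structure theory of analytic curves \cite{BPR}. An open disk does not meet the skeleton of the stable model, so it lies in one component of the complement of the skeleton. That component is the residue disk of a smooth point on a semistable model dominating the stable one. The dualizing sheaf pulls back to the dualizing sheaf. Hence $\omega = \Phi(t_1)\,dt_1$ in a coordinate $t_1$ of the residue disk, with $|\Phi| \leq 1$. Since $|t_1|<1$, the power series $t_1(t)$ has integral coefficients. So $\Phi(t_1(t))\,t_1'(t)$ is bounded by one, and so are its coefficients.
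\end{proof}

\section{Proof of Theorem \ref{thm_height}} \label{Sec_proof_height}

\subsection{An auxiliary double cover}

In order to treat all genera at once, choose six distinct nonzero perfect squares $a_{m+1},\dots,a_{m+6}$, different from $a_1,\dots,a_m$. Let $X$ be the double cover of $S$ defined by
$$\xi^2 = (z-a_{m+1})\cdots(z-a_{m+6}).$$
It has $2d$ sheets over the sphere, and its genus $\tilde g = 2g-1+3d$ lies between $2$ and $Cmd$. The curve $X$ and the two points $P_\pm$ over $P_0$ are defined over $K$. Put
$$H = 1+\max_{j \leq m+6} h(a_j), \qquad \mu = m+2, \qquad k = \mu d^2+1 .$$
For Theorem \ref{thm_height} we take the new points among the first $m+6$ positive squares, so their heights are at most $2\log(m+6)$.

Expand a holomorphic differential on $X$ as $\omega = \sum_n c_n^\pm z^n dz$ at $P_\pm$, and let
$$\iota(\omega) = (c_n^+,c_n^-)_{0 \leq n<k} \in \CC^{2k}.$$
By the Riemann--Hurwitz formula, $2\tilde g-2 \leq 2\mu d<2k$, so $\iota$ is injective. Its image $Z$ is defined over $K$. We define $h(Z)$ as the height of the Pl\"ucker vector of $Z$, using Euclidean norms at the infinite places and maximum norms at the finite ones. By the product formula, $h(Z) \geq 0$.

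\begin{lem} \label{lem_jets}
We have $h(Z) \leq (dm)^C H$. Moreover, with respect to the $L^2$ norm on the complex curve $X$, the logarithms of the singular values of $\iota$ are at most $D(dm)^C H$ in absolute value.
\end{lem}

\begin{proof}
Choose $K' \supset K$ over which $X$ has a stable model. Put $\lambda_\nu = \log(\|\iota\Omega\|_\nu/\|\Omega\|_\nu)$, where $\iota$ acts on the top exterior power. By the definitions,
\begin{equation} \label{Eqn_slope}
\sum_\nu \epsilon_\nu\lambda_\nu = h(Z) + h_F(X).
\end{equation}
Let $\rho_\nu = \min(1,|a_1|_\nu,\dots,|a_{m+6}|_\nu)$. There is no branch point in the disk $|z|_\nu<\rho_\nu$.

At an infinite place, integration over the lifts of this disk at $P_\pm$ gives
$$\sum_{n,\pm} \frac{\pi\rho_\nu^{2n+2}}{n+1}\,|c_n^\pm|_\nu^2 \leq \|\omega\|_\nu^2 .$$
So $\iota$ has norm at most $(c_\nu/\rho_\nu)^k$, with $c_\nu=2$. At a finite place over $q$, Theorem \ref{thm_DR} and Lemma \ref{lem_disk} give $|c_n^\pm|_\nu \leq (c_q/\rho_\nu)^{n+1}\|\omega\|_\nu$. Thus the same bound holds, with $c_\nu=4d$ for $q \leq 2d$ and $c_\nu=1$ for $q>2d$. Hence
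$$\lambda_\nu \leq b_\nu := \tilde g k\log(c_\nu/\rho_\nu), \qquad b_\nu \geq 0 .$$
Since $h(1/a)=h(a)$,
$$B := \sum_\nu \epsilon_\nu b_\nu \leq \tilde g k\big(\log 2 + 2d\log(4d) + (m+6)H\big) \leq (dm)^C H .$$
Now (\ref{Eqn_slope}) and Theorem \ref{thm_Bost} give $h(Z) \leq B + C\tilde g$.

The places of $K'$ over the given embedding $K \subset \CC$ have total weight at least $1/D$. They all have the same value $\lambda_\nu=\lambda$, which is the logarithm of the product of the singular values. Bound all the other terms in (\ref{Eqn_slope}) by $b_\nu$, and use $h(Z) \geq 0$ and Theorem \ref{thm_Bost}. This gives $\lambda \geq -D(B+C\tilde g)$. Each singular value is at most $(2/\rho_\nu)^k \leq e^{DB}$. The lower bound for their product therefore bounds each of them from below.
\end{proof}

For any nonzero Pl\"ucker coordinate, $Z$ has a basis $\iota(\omega_1),\dots,\iota(\omega_{\tilde g})$ whose corresponding minor is the identity matrix. We call it a \emph{normalized basis}. Its entries lie in $K$, and the nonzero ones are, up to sign, ratios of Pl\"ucker coordinates with a common denominator. So their joint height is at most $h(Z)$.

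\subsection{From differentials to an equation} \label{Sec_equation}

Let $\omega^*$ be the image of $\omega$ under the involution of $X$ over $S$. The function
$$Y_\omega = (z-a_1)\cdots(z-a_m)\;\xi\;\frac{\omega-\omega^*}{dz}$$
descends to $S$. It has no poles over finite points, and it is $O(|z|^\mu)$ over $\infty$.

As $\omega$ varies, $\xi(\omega-\omega^*)$ runs through all differentials on $S$ with poles bounded by $3p^*(\infty)$. Indeed, dividing such a differential by $\xi$ gives a holomorphic anti-invariant one on $X$. This linear system has degree $2g-2+3d \geq 2g+1$, so it separates points. Hence, for each $P \neq P_0$ over $0$, the linear form $\omega \mapsto Y_\omega(P)-Y_\omega(P_0)$ is nonzero. It vanishes at
\begin{equation} \label{Eqn_combination}
\omega = \omega_1 + t\,\omega_2 + \dots + t^{\tilde g-1}\omega_{\tilde g}
\end{equation}
for fewer than $\tilde g$ values of $t$. So for some integer $0 \leq t \leq d\tilde g$, the function $Y_\omega$ separates $P_0$ from the rest of its fiber. Then it has degree $d$ over $\CC(z)$.

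Consider the following linear system for the coefficients of $F$:
\begin{equation} \label{Eqn_system}
F = Y^d + \sum_{n<d} F_n(z)\,Y^n, \quad \deg F_n \leq \mu(d-n), \quad F(z,Y_\omega) = O(z^k) \text{ at } P_0 .
\end{equation}
The characteristic polynomial of $Y_\omega$ is a solution. For any solution, the function $F(z,Y_\omega)$ has at most $\mu d^2<k$ poles, so it vanishes identically. Therefore (\ref{Eqn_system}) has a unique solution if $Y_\omega$ has degree $d$, and this solution is an equation of the cover. If the degree is smaller, the solution is not unique, because the minimal polynomial can be added to it.

The first $k$ Taylor coefficients of $Y_\omega$ are obtained from $c_n^+-c_n^-$ and the binomial series for $\xi$. By Lemma \ref{lem_jets}, they lie in $K$ and have joint height at most $(dm)^C H$. The system (\ref{Eqn_system}) has size $(dm)^C$, and its entries are Taylor coefficients of the powers $Y_\omega^n$ with $n \leq d$. Cramer's rule gives $F \in K[z,Y]$ and $h(F) \leq (dm)^C H$. This proves Theorem \ref{thm_height}.

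\section{Proof of Theorem \ref{thm_exact}}

Take $a_{m+j} = (2^L+j)^2$. Then $X$ has explicit covering data of size $O(s)$ satisfying (\ref{Eqn_norm}), and $H \leq s^C$. We apply Section \ref{Sec_spaces} to $X$.

\subsection{Computation of holomorphic differentials} \label{Sec_diff}

The lifted rays, together with their endpoints, form a graph on $X$ whose complement consists of disks. The fundamental cycles $c$ of a spanning tree of this graph generate $H_1(X,\ZZ)$. There are at most $s^C$ of them. Let $\Phi_c$ be the multivalued harmonic function whose periods are the intersection numbers with $c$, and put $\omega_c = 2\partial\Phi_c$. Then $\|\omega_c\| = \|\nabla\Phi_c\|$.

Let $\W_c$ be the affine space of functions which have these periods and are locally of the form required in $\W$. In coordinates, it is described by prescribing unit jumps along the rays in $c$. For the smallest permitted $J$, it contains a piecewise bilinear function whose nodal values on each sheet are bounded by $s^C$. Dirichlet's principle then gives $\|\omega_c\| \leq e^{s^C}$. The mean value inequality on the disks of radius $r$ and on the $\zeta_P$-disks shows that $\Phi_c$ is $C\|\omega_c\|$-regular.

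For general $J$, minimize the Dirichlet integral on $\W_c$. This amounts to solving a rational linear system of polynomial size. Since $\Phi_c$ is harmonic,
$$\|\nabla w\|^2 = \|\nabla\Phi_c\|^2 + \|\nabla(w-\Phi_c)\|^2 \qquad \text{for } w \in \W_c .$$
By Lemma \ref{lem_approx}, a minimizer therefore satisfies $\|\nabla(w-\Phi_c)\| \leq e^{s^C}2^{-J/(4d)}$. Apply Lemma \ref{lem_recover} to $\omega_c/dz$ and $w_x-iw_y$ on the squares of side $1/4$ centered at $P_\pm$. We conclude that the matrix $\Xi$ with columns $\iota(\omega_c)$ can be computed to $N$ digits in time $(s+N)^C$.

The $\omega_c$ generate a lattice of covolume one in the space of holomorphic differentials. Indeed, the intersection form is unimodular and the Hodge star is an isometry. So some $2\tilde g$ of them span a parallelepiped of volume at least one, with edges of length at most $e^{s^C}$. Together with Lemma \ref{lem_jets}, this shows that
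\begin{equation} \label{Eqn_condition}
\Xi \text{ has image } Z, \text{ and its nonzero singular values lie in } \big[e^{-Ds^C},\, e^{Ds^C}\big].
\end{equation}

\subsection{Algorithm for the equation}

First assume that an upper bound for the degree of $K$ is known, and denote it by $D$. All numerical computations below are carried out with $(s+D)^C$ digits.

\medskip
\noindent \textbf{Step 1.} Compute $\Xi$ as in Section \ref{Sec_diff}. Approximate the orthogonal projector $\Pi$ onto $Z$ by $\Xi\Xi^*(\Xi\Xi^*+\varepsilon)^{-1}$. By (\ref{Eqn_condition}), the error is at most $\varepsilon e^{Ds^C}$.

\medskip
\noindent \textbf{Step 2.} Find a normalized basis. Let $\pi_{I'}$ be the Pl\"ucker coordinates of $Z$. By the Cauchy--Binet formula, the principal minors of $\Pi$ are
$$\det \Pi_{I,I} = \sum_{I' \supset I}|\pi_{I'}|^2 \Big/ \sum_{I'}|\pi_{I'}|^2 .$$
By Liouville's inequality, each of them is either zero or at least $2^{-2k}e^{-2Dh(Z)}$. So their vanishing can be decided numerically. Adding one index at a time, we find a set $I$ with $\tilde g$ elements and $\pi_I \neq 0$. The columns of $\Pi$ indexed by $I$, multiplied on the right by $\Pi_{I,I}^{-1}$, form a normalized basis. The inverse has norm at most $1/\det\Pi_{I,I}$, so only polynomially many digits are lost.

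\medskip
\noindent \textbf{Step 3.} Recognize the entries of this basis. They have degree at most $D$ and height at most $s^C$. The algorithm of Kannan, Lenstra and Lov\'asz \cite{KLL} recovers the minimal polynomial of such a number from $(s+D)^C$ digits, in polynomial time.

Adjoin these numbers and the $a_j$ to $\QQ$ one at a time, using polynomial time factorization over number fields \cite{Len}. All of them lie in $K$, so there are at most $\log_2 D$ proper extensions. At each one, a primitive element is obtained by adding to the previous one an integer multiple, at most $D^2$, of the new number. Hence all bit lengths remain polynomial.

\medskip
\noindent \textbf{Step 4.} For $t=0,\dots,d\tilde g$, form (\ref{Eqn_combination}) and solve (\ref{Eqn_system}) by exact linear algebra. Output the solution of the first system which has exactly one. By Section \ref{Sec_equation}, this is an equation of the cover.

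\medskip
If no bound is known, run these steps with the guesses $D=1,2,4,\dots$, stopping each run when it exceeds its polynomial time bound. Test every output $F$ as follows. Check that its discriminant is nonzero. By Lemma \ref{lem_monodromy}, check that the monodromy is trivial around every zero of the discriminant other than the $a_j$. Then compute the monodromy along the loops $\gamma_j$, translated slightly to avoid those zeros, and check that it is simultaneously conjugate to $(\sigma_1,\dots,\sigma_m)$. By transitivity, a conjugation is determined by the image of one sheet, so only $d$ cases need to be tried.

An output passes this test exactly when it is an equation of the cover. This happens at the latest when the guess reaches $[K:\QQ]$. The proof of Theorem \ref{thm_exact} is complete.

\section{Discussion}

We have not optimized the exponents and have not implemented the algorithms. For a few digits, circle patterns are likely to be much faster. Our results do not address the convergence of the patterns of \cite{BDS} themselves. Nor do they cover polyhedral surfaces with general edge lengths, or the passage from an arbitrary Fuchsian group back to an equation.

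\end{document}
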